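\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{xustheorem}{Xu's Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
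\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boundedness of Simple Flops]{Boundedness of Simple Flops in Every
Dimension via Deformations of Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{}

When a smooth threefold is flopped along an irreducible curve, the curve can
be contracted to a Gorenstein singular point. Infinitely many singularities
arise in this way, but Katz and Morrison \cite{KaM} showed that they fall into
six families. The families are told apart by Koll\'ar's \emph{length}
\cite{CKM}, the generic multiplicity of the scheme-theoretic fiber. Kawamata
\cite{Ka2} found a second proof, and the classification has recently been
carried further by Brown and Wemyss \cite{BW}.

The source of this finiteness is Reid's observation that the general surface
section of the singularity is a rational double point. Nothing of the kind is
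true when the exceptional fiber has larger dimension. Already for the ordinary
flop of a plane in a fivefold, the general surface section is a cone over an
elliptic curve. Classifications are available under extra hypotheses, for
instance for symplectic fourfolds \cite{WW}. But we know of no earlier bound
for the length, or for the multiplicity of the singular point, even when the
fiber is a projective plane in a fourfold. The normal bundle of a flopping
center need not be negative, so the functions which contract it might, for all
one knows, first appear in infinitesimal neighborhoods of very high order.

We show here that the finiteness persists in every dimension. Let
$\pi\colon Y\to X$ be a crepant resolution in dimension $n$, and suppose that
the reduced fiber $F$ over a point $P$ is smooth of Picard number one. Then the
length and the multiplicity of $P$ are bounded in terms of $n$ alone, and $X$
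degenerates to a member of one of finitely many families of cones. This is a
special case of our main theorem, which allows $F$ to be arbitrary, and bounds
the same invariants in terms of $n$ and the abstract projective variety $F$.

The basic problem is to produce enough functions on $X$ which vanish to low
order along $F$. We extract from $X$ a divisor $S$ of bounded discrepancy, and
the problem becomes that of bounding the Cartier index of $S$. We do this by
looking at the numbers $v(S)$ modulo $\Z$, as $v$ runs through the valuations
of bounded discrepancy. On the smooth variety $Y$, multiplier ideals show that
these numbers miss an interval of definite size. On the other hand, we prove
that if $S$ has index $r$, then they include every nonzero multiple of $1/r$.

The second statement holds for all log terminal singularities, and extends to
them the fact that an element of finite order in $GL_n$ has age less than $n$.
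It is proved by a dimension count for a planar Riemann surface which breaks
into a union of disks. The count is modeled on Mori's method. The
finite-dimensional spaces of disks are an analytic version of those of
Grinberg, Kazhdan and Drinfeld \cite{Dr}. To start the count we need free
rational curves in the smooth loci of Fano varieties, whose existence is the
main result of a recent preprint of Z.~Xu \cite{X}; see also Chen and Tseng
\cite{CT}. We also rely on boundedness theorems of Birkar \cite{Bi1,Bi2},
Kawakita \cite{Kk}, and C.~Xu and Zhuang \cite{XZ1,XZ2}.

Section 1 contains the statement of the main theorem. Sections 2, 3 and 4 are
about arcs on log terminal singularities, and lead to the theorem on residue
classes. In section 5 we compare orders of vanishing at different points of
$F$, and in section 6 we bound the index of $S$. Section 7 bounds the order of
a section of an anti-ample line bundle, which is what is needed for the length.
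The proof of the main theorem is completed in section 8.

\section{Fibers, local volumes, and the statement of the main theorem.}

We work over $\C$, with the terminology of \cite{KM}. Standard facts about
multiplier ideals $\JJ(\cdot)$ are taken from \cite{Laz}. We write $A_X(v)$ for
the log discrepancy of a valuation. A valuation is \emph{integral} if it is
$m\cdot\ord_E$ for a prime divisor $E$ over $X$ and an integer $m\ge1$.

A \emph{crepant resolution} is a projective birational morphism
$\pi\colon Y\to X$ from a smooth variety to a normal one, such that $K_Y$ has
degree zero on all contracted curves. By the base point free theorem, $X$ then
has Gorenstein canonical singularities and $K_Y=\pi^*K_X$. Every flopping
contraction of a smooth variety is an example. We fix a closed point $P\in X$,
and put $F=\pi^{-1}(P)_{\mathrm{red}}$, with irreducible components $F_i$ and
ideal sheaf $I_F$.

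\begin{definition}
The \emph{length} of $P$ along $F_i$ is the length of $\OO_Y/\fm_P\OO_Y$ at the
generic point of $F_i$. The \emph{degree} of $F$ is the least value of
$\sum_i H^{\dim F_i}\cdot F_i$, where $H$ is an ample line bundle on $F$. We
call $\pi$ \emph{simple at} $P$ if $F$ is smooth of Picard number one.
\end{definition}

The degree depends only on the abstract variety $F$. It involves neither the
normal bundle nor any thickening of $F$. The irreducible small resolutions of
\cite{KaM} have $F\cong\PP^1$, so they are simple.

The role of the general hyperplane section will be played by a degeneration.
Recall from \cite{Li} that the \emph{local volume} $\hvol(P,X)$ is the infimum
of $A_X(v)^n\vol(v)$ over the real valuations centered at $P$, where
\[
\vol(v)=\lim_{m\to\infty}\frac{n!}{m^n}\dim \OO_{X,P}/\{h : v(h)\ge m\}.
\]
Every klt singularity has a canonical degeneration to a K-semistable Fano cone
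of the same local volume; see \cite{XZ2}.

\begin{maintheorem}
For all positive integers $n$ and $d$ there is an integer $C$ with the
following property. Let $\pi\colon Y\to X$ be a crepant resolution of dimension
$n$, and let $P\in X$ be a point whose reduced fiber $F$ has degree at most
$d$. Then:
\begin{enumerate}
\item $I_F^{\,C}\subset\fm_P\OO_Y$, and the length of $P$ along each component
of $F$ is at most $C$;
\item the multiplicity and the embedding dimension of $X$ at $P$ are at most
$C$;
\item $\hvol(P,X)\ge 1/C$.
\end{enumerate}
Moreover, the scheme-theoretic fibers $\pi^{-1}(P)$ form a bounded family, and
so do the K-semistable cones to which the singularities $P\in X$ degenerate.
\end{maintheorem}

\begin{corollary}\label{cor}
For crepant resolutions which are simple at $P$, all of these conclusions hold
with bounds depending only on the dimension. In particular, in each dimension
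only finitely many lengths occur for simple flops of smooth varieties.
\end{corollary}

\begin{remark}
The singularities themselves are not bounded, as the equations
$xy=z^2-t^{2m}$ show. Some hypothesis on $F$ is needed, since the $A_m$ surface
singularity has local volume $4/(m+1)$. The smoothness of $Y$ is needed too:
the threefold $xy=z(z^m+t^{m+1})$ has a small partial resolution with fiber
$\PP^1$, and its local volume is at most $32/(m+1)$. Our constants are not
explicit. We do not know whether corollary \ref{cor} remains true for singular
$F$ of Picard number one.
\end{remark}

The general result on which the proof rests is the following.

\begin{theorem}\label{thm:age}
Let $Z$ be a klt variety of dimension $n$, and let $S$ be a $\Q$-Cartier Weil
divisor whose Cartier index at some point is $r$. Then for each $j$ with
$0<j<r$ there is an integral valuation $v$ such that
\[
v(S)\equiv j/r \pmod{\Z}\qquad\text{and}\qquad A_Z(v)<n.
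\]
\end{theorem}

This is a twisted counterpart of Shokurov's conjectured bound for minimal log
discrepancies. That bound was proved for isolated Fano cones by Li and Zhou
\cite{LZ}, using orbifold curves, and a general proof has been given by Landi
\cite{La}. We do not use these results.

\section{Deformations of arcs.}

In this section $Z$ is a normal affine variety of dimension $n$ with $K_Z$
$\Q$-Cartier, and $N\subset Z$ is a closed subset of codimension at least two
which contains the singular locus. An \emph{arc} is a holomorphic germ
$\gamma\colon(\C,0)\to Z$ whose image is not contained in $N$.

\begin{definition}
The arc $\gamma$ is \emph{smoothable} (off $N$) if there is a holomorphic germ
$\Phi\colon(\C^2,0)\to Z$ with $\Phi(w,0)=\gamma(w)$ and
$\Phi^{-1}(N)\subset\{0\}$.
\end{definition}

This is automatic when $\gamma(0)\notin N$. It does not depend on the
coordinate $w$, and it passes from $\gamma(w)$ to $\gamma(w^m)$. By Artin's
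theorem \cite{Ar1}, it is enough to find a formal $\Phi$ extending $\gamma$ for
which the ideal of $N$ pulls back to an ideal of finite colength.

Fix an arc $\gamma$. Choose a linear projection
$x=(x_1,\dots,x_n)\colon Z\to\C^n$ which is \'etale at a general point of
$\gamma$. Choose a regular function $\Delta_0$, not identically zero on
$\gamma$, which vanishes on $N$ and wherever $x$ is not \'etale. For large $m$
the operators $\Delta_0^m\,\partial/\partial x_i$ are derivations of $\C[Z]$.
We put $\Delta=\Delta_0^{m+1}$, and let $J$ be the $\Q$-Cartier divisor of
$dx_1\wedge\dots\wedge dx_n$. The first lemma is a form of Tougeron's implicit
function theorem.

\begin{lemma}\label{lem:flow}
There is a holomorphic map $e$ from a neighborhood of $Z\times\{0\}$ in
$Z\times\C^n$ to $Z$ such that $e(p,0)=p$ and
\[
x(e(p,b))=x(p)+\Delta(p)\,b .
\]
Moreover, $e(p,b)\in N$ if and only if $p\in N$.
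\end{lemma}

\begin{proof}
Let $\xi_a=\Delta\sum a_i\,\partial/\partial x_i$ for small $a\in\C^n$. This is
$\Delta_0$ times a derivation. So its flow fixes $\{\Delta=0\}$ pointwise and
multiplies $\Delta$ by a unit. Integrating, we get
$x(\exp(\xi_a)p)=x(p)+\Delta(p)\,\eta(p,a)\,a$, where $\eta$ is holomorphic and
$\eta(p,0)=1$. Now solve $b=\eta(p,a)\,a$ for $a$.
\end{proof}

Next we describe the curves which will be mapped to $Z$. Fix $k\ge1$ and a
polynomial $Q(w)$ of degree $k$ with distinct roots $w_1,\dots,w_k$. Put
\begin{equation}\label{eq:u}
u_j=\frac{s}{Q'(w_j)(w-w_j)},\qquad\text{so that}\qquad
u_1+\dots+u_k=\frac{s}{Q(w)} .
\end{equation}
Choose $\rho$ so small that $\Delta\circ\gamma$ has no zero with
$0<|u|\le2\rho$. For small $s\ne0$, let $C_s\subset\PP^1$ be the set on which
all $|u_j|\le\rho$. It is a sphere with $k$ holes, and we embed it in $\C^k$ by
the $u_j$. As $s\to0$ it degenerates to the union $C_0$ of the disks of radius
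$\rho$ in the $k$ coordinate axes. For $k=1$, every $C_s$ is the disk
$|u_1|\le\rho$.

Suppose given a holomorphic family of maps $\alpha_s\colon C_s\to Z$ such that
$\alpha_0=\gamma$ on each of the $k$ disks. Fix $M\ge\ord_\gamma\Delta$, and
let $V$ be the vector space of $\C^n$-valued functions
\[
R=R_0+R_1(u_1)+\dots+R_k(u_k),
\]
where $R_0$ is constant and the other $R_j$ are polynomials of degree at most
$M$ without constant term. Let $\LL$ be the set of small $(s,R)\in\C\times V$
for which $x\circ\alpha_s+R$ lifts to a map $\alpha_{s,R}\colon C_s\to Z$ close
to $\alpha_s$. Let $\LL^\circ\subset\LL$ be the subset on which $s\ne0$ and the
lift avoids $N$.

\begin{lemma}\label{lem:model}
\quad
\begin{enumerate}
\item $\LL$ and $\LL\setminus\LL^\circ$ are closed analytic subsets near the
origin, and $\alpha_{s,R}$ depends holomorphically on $(s,R)\in\LL$.
\item At each point of $\LL^\circ$, the codimension of $\LL$ is at most
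$k\ord_\gamma J$.
\item If every germ of $\alpha_s$ is smoothable for all small $s\ne0$, then the
origin lies in the closure of $\LL^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near the boundary circle $|u_j|=\rho$ the lift exists and is unique,
because $x$ is \'etale there. Embed $Z$ in an affine space, and let $y_j(u_j)$
be the Laurent series of this lift. It depends holomorphically on $(s,R)$. Let
$y_j^+$ be its part with positive exponents.

A holomorphic function on $C_s$ has the form $c+\sum h_i(u_i)$ with $h_i(0)=0$,
and on the $j$th circle the terms with $i\ne j$ contain no positive powers of
$u_j$. So the $y_j$ extend over $C_s$ exactly when the functions
$y_j-\sum_i y_i^+(u_i)$ on the $k$ circles are all equal to one constant. On
the $j$th circle each $u_i$ is holomorphic in $(u_j,s)$, including at $s=0$.
These conditions are therefore holomorphic equations in $(s,R)$. The extension
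maps to $Z$ and is a lift, by the identity theorem. The lifts avoid $N$ near
the boundary, so by Remmert's theorem those which meet $N$ form an analytic
subset.

(2) Let $\alpha$ be the lift at a point of $\LL^\circ$. By the argument
principle, $\alpha^*J$ has degree $k\ord_\gamma J$. Around a point at which it
has multiplicity $m$, choose a small closed disk mapping into a coordinate
chart of $Z$. On the Banach space of maps from this disk to the chart, the
derivative at $\alpha$ of $\beta\mapsto x\circ\beta$ is multiplication by a
matrix whose determinant has $m$ zeros, none on the boundary. It is injective,
with closed image of codimension $m$. Hence the existence of a nearby lift on
this disk is expressed by $m$ holomorphic equations. Away from these disks $x$
is \'etale along $\alpha$, so local lifts fit together.

(3) Fix a small $s\ne0$. For each zero $p$ of $\Delta\circ\alpha_s$, let
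$\Psi_p(\cdot,\lambda)$ be a smoothing of the germ of $\alpha_s$ at $p$. The
zero scheme of $\Delta\circ\alpha_s$ has length $k\ord_\gamma\Delta\le kM$. The
components of the elements of $V$ are all the rational functions of $w$ with
poles of order at most $M$ at the $w_j$, and these take arbitrary values on
such a scheme. By Weierstrass division, there are $R_\lambda\in V$ and
functions $b_p(\cdot,\lambda)$, holomorphic in $\lambda$ and zero at
$\lambda=0$, such that near each $p$
\[
x\circ\alpha_s+R_\lambda=x\circ\Psi_p+(\Delta\circ\Psi_p)\,b_p .
\]
By lemma \ref{lem:flow}, $e(\Psi_p,b_p)$ is a lift near $p$, and it avoids $N$
for small $\lambda\ne0$. As before, the local lifts fit together. Thus $(s,0)$
is in the closure of $\LL^\circ$. Now let $s\to0$.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $\Phi(w,s)$ be a holomorphic germ such that $\Phi(w,0)=\gamma(w)$ is an
arc. If every germ of $\Phi(\cdot,s)$ near the origin is smoothable for all
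small $s\ne0$, then $\gamma$ is smoothable.
\end{lemma}

\begin{proof}
Apply lemma \ref{lem:model} with $k=1$. There is a holomorphic curve in $\LL$
which starts at the origin and otherwise lies in $\LL^\circ$. The corresponding
family of lifts is a smoothing.
\end{proof}

\section{Smoothable arcs with a prescribed symmetry.}

A \emph{Koll\'ar component} of a klt singularity $z\in Z$ is the exceptional
divisor $E$ of a projective birational morphism $Z_1\to Z$ which is an
isomorphism away from $z$, such that $E$ is prime, $(Z_1,E)$ is plt, and $-E$
is $\Q$-Cartier and relatively ample. Koll\'ar components exist, and they pull
back to Koll\'ar components under finite crepant morphisms
\cite[\S2]{LX}. So if a finite group acts on $Z$ and fixes $z$, we can obtain an
invariant one from the quotient.

We will use the following result \cite[Theorem 1.1]{X}.

\begin{xustheorem}
Every klt Fano variety $T$ admits a nonconstant morphism $f$ from $\PP^1$ to
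its smooth locus such that the pullback of the tangent bundle is nef.
\end{xustheorem}

\begin{lemma}\label{lem:cap}
Let $Z$ be klt of dimension $n\ge2$, let $N$ be as in section 2, and let
$E\subset Z_1$ be a Koll\'ar component over $z$. There are an integer
$\delta\ge2$ and a dense open subset $E^\circ\subset E$ such that an arc is
smoothable whenever its lift to $Z_1$ meets $E$ at a point of $E^\circ$, with
multiplicity divisible by $\delta$.
\end{lemma}

\begin{proof}
Let $\fa_i\subset\C[Z]$ be the ideal of functions with $\ord_E\ge i$. The Rees
algebra $\mathcal R=\bigoplus_{i\in\Z}\fa_i\tau^{-i}$ is finitely generated and
flat over $\C[\tau]$. Put $G=\mathcal R/\tau\mathcal R$. Then $Z_0=\Spec G$ is
a klt cone with $\Proj G=E$, and the projective cone $T=\Proj G[y]$, with
$\deg y=1$, is a klt Fano variety \cite[\S2]{LX}, \cite[\S2.4]{XZ2}. Let
$N_0\subset Z_0$ be defined by the initial forms of the functions vanishing on
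$N$. It has codimension at least two.

Xu's theorem gives a free rational curve in the smooth locus of $T$. Its
deformations cover a dense open subset, and a general one avoids any given
subset of codimension two \cite[II.3]{Ko2}. So we can make it avoid the vertex
and the image of $N_0\times\C$. We can also make it lie in the open set over
which $(Z_0\times\C)\setminus\{0\}\to T$ is a principal $\C^*$-bundle, since
the complement of that set has codimension at least two.

Pull back this bundle to $\PP^1$ and project to $Z_0$. We obtain a map
$\Phi_0\colon\C^2\to Z_0$, homogeneous of some degree $\delta>0$, which takes
$\C^2\setminus\{0\}$ to the smooth locus of $Z_0\setminus N_0$. The pullback of
the tangent bundle of $Z_0$ descends to a bundle $\EE$ on $\PP^1$. It is a
direct summand of an extension of a nef bundle by $\OO$, so it is nef. The
images of the maps $\Phi_0$ cover the cone over a dense open subset
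$E^\circ\subset E$, along which we may assume $Z_1$ to be smooth. Composing
with self-maps of $\PP^1$, we can replace $\delta$ by any multiple without
changing $E^\circ$.

It is therefore enough to treat an arc $\gamma$ which meets $E^\circ$ with
multiplicity exactly $\delta$. The coefficients of $w^{\delta i}$ in
$\gamma^*\fa_i$ define a point of $Z_0$, and we may assume that this point is
$\Phi_0(1,0)$. Let $B$ be the blowup of $\C^2$ at the origin, let $\Sigma$ be
the exceptional curve, and let $\Lambda$ be the proper transform of the
$w$-axis. Together, $\Phi_0$ and $\gamma$ define for $j=1$ a graded
homomorphism
\[
\mathcal R\longrightarrow
\bigoplus_i H^0\bigl(\OO_{j\Sigma+\Lambda}(-\delta i\Sigma)\bigr)
\]
which takes $\tau$ to the canonical section of $\OO(\delta\Sigma)$. Since
$\Spec\mathcal R$ is smooth over $\C[\tau]$ along the smooth locus of $Z_0$,
such a homomorphism extends locally from $j$ to $j+1$. The local extensions
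form a torsor under $\EE\otimes\OO_\Sigma(-j\Sigma-\Lambda)=\EE(j-1)$, whose
$H^1$ vanishes.

Passing to the limit, we get a formal map $\Phi$ from $(\C^2,0)$ to $Z$ which
extends $\gamma$. For $h\in\fa_i$, the function $\Phi^*h$ has order at least
$\delta i$, and its term of that degree is the pullback under $\Phi_0$ of the
class of $h$ in $G_i$. As $\Phi_0^{-1}(N_0)\subset\{0\}$, the ideal of $N$
pulls back to an ideal of finite colength.
\end{proof}

\begin{proposition}\label{prop:sym}
Let $Z$ be an affine klt variety, and let $g$ be an automorphism of finite
order fixing a point $z$. Let $N$ be as in section 2, and let
$\Omega\supset N$ be a proper closed subset of $Z$. Then there are a root of
unity $\zeta$ and a smoothable arc $\gamma$, not contained in $\Omega$, such
that $\gamma(0)=z$ and $\gamma(\zeta w)=g\gamma(w)$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$, take a coordinate which linearizes $g$. For
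$n\ge2$, let $E\subset Z_1$ be an invariant Koll\'ar component, and let
$\delta$ be given by lemma \ref{lem:cap}. An equivariant resolution of $E$ has
$H^i(\OO)=0$ for $i>0$. So by the holomorphic Lefschetz formula, $g$ fixes a
point $z_1\in E$.

Near $z_1$, choose a semi-invariant equation for the least Cartier multiple of
$E$, and take a root $t$ of it to form the index one cover $Z_2\to Z_1$. This
cover is \'etale in codimension one, and has a single point $z_2$ over $z_1$.
The automorphism $g$ lifts to one of finite order with $t\circ g=\chi t$, where
$\chi$ is a root of unity. The divisor $E_2=\{t=0\}$ is Cartier and
$(Z_2,E_2)$ is plt, so $E_2$ is klt. We take $Z_2$ to be affine and invariant,
with $E_2$ irreducible.

Let $N'$ and $\Omega'$ be the closures in $Z_2$ of the inverse images of
$N\setminus\{z\}$ and $\Omega\setminus\{z\}$. Let $N_2$ be the union of
$N'\cap E_2$ and the singular locus of $E_2$. It has codimension at least two
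in $E_2$. We first note the following.

\smallskip
$(*)$ \emph{If a germ in $Z_2$ starts at a point of $E_2\setminus N_2$, and $t$
vanishes on it to a finite order divisible by $\delta$, then its image in $Z$
is smoothable.}
\smallskip

Indeed, $Z_2$ is smooth at that point, $t$ is one of a system of coordinates,
and the inverse image of $N$ is locally contained in $E_2$. A general
translation in the other coordinates moves the germ to one covered by lemma
\ref{lem:cap}. So $(*)$ follows from lemma \ref{lem:trans}.

Since $dt\ne0$ at the generic point of $E_2$, there is a semi-invariant
derivation $\xi_1$ of $\C[Z_2]$ with $\xi_1(t)\notin(t)$. Taking a product of
conjugates, we find an invariant function $h\notin(t)$ which is divisible by
$\xi_1(t)$ and vanishes on $\Omega'$. Put $\xi=(h^2/\xi_1(t))\,\xi_1$. Then
$\xi(t)=h^2$ and $g_*\xi=\chi\xi$. As $\xi$ is $h$ times a derivation, its flow
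fixes $\{h=0\}$ pointwise and multiplies $h$ by a unit. Thus
\[
t(\exp(a\xi)p)=t(p)+a\,h(p)^2\cdot(\text{unit}).
\]

By induction there is an arc $\Gamma$ in $E_2$ starting at $z_2$, smoothable
off $N_2$, such that $h\circ\Gamma\ne0$ and $\Gamma(\zeta w)=g\Gamma(w)$.
Replacing $\Gamma(w)$ by $\Gamma(w^q)$, and $\zeta$ by a suitable $q$th root,
we may assume that the order of $\zeta$ is divisible by $\delta$ times the
order of $\chi$. Then $\chi=\zeta^c$ for a positive multiple $c$ of $\delta$.
Let $\Psi(w,s)$ be a smoothing of $\Gamma$ in $E_2$, and define
\[
\Phi_2=\exp\bigl(w^c\,(h\circ\Psi)^{\delta-2}\,\xi\bigr)\Psi ,
\qquad\text{so that}\qquad
t\circ\Phi_2=w^c\,(h\circ\Psi)^{\delta}\cdot(\text{unit}).
\]
Let $\Phi$ be the image of $\Phi_2$ in $Z$, and put $\gamma(w)=\Phi(w,0)$. We
have $\gamma(\zeta w)=g\gamma(w)$, because $\zeta^c=\chi$.

Where $t\circ\Phi_2\ne0$, we also have $h\circ\Phi_2\ne0$, so there $\Phi$
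avoids $\Omega$. In particular $\gamma$ is not contained in $\Omega$. Where
$t\circ\Phi_2=0$ and $s\ne0$, we have $\Phi_2=\Psi\in E_2\setminus N_2$, and the
germ of $\Phi(\cdot,s)$ is smoothable by $(*)$. Lemma \ref{lem:trans} now shows
that $\gamma$ is smoothable.
\end{proof}

\section{Valuations in a given residue class.}

In this section $N$ is the singular locus of $Z$.

\begin{proposition}\label{prop:count}
Let $Z$ be an affine klt variety of dimension $n$, and let $S$ be an effective
$\Q$-Cartier Weil divisor. Let $\gamma$ be an arc, not contained in $S$, with
$\ord_\gamma S\notin\Z$. If $\gamma(w^k)$ is smoothable, then there is an
integral valuation $v$ with $v(S)\equiv\ord_\gamma S\pmod\Z$ and
$A_Z(v)\le n(k-1)/k$.
\end{proposition}

\begin{proof}
We use the notation of section 2, choosing $\Delta_0$ to vanish on $S$ as well,
and we take $\alpha_s=\gamma(u_1+\dots+u_k)$. By (\ref{eq:u}), for $s\ne0$ this
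map meets $\{\Delta=0\}$ only at $w=\infty$, where $u_1+\dots+u_k$ is the $k$th
power of a local coordinate. So all of its germs are smoothable. By lemma
\ref{lem:model}, the closure of $\LL^\circ$ has a component through the origin
of codimension at most $k\ord_\gamma J$. Intersecting it with $\{s=0\}$, we
obtain an irreducible germ $\LL_0\subset V$, contained in the closure of
$\LL^\circ$, with
\begin{equation}\label{eq:upper}
\operatorname{codim}\LL_0\le k\ord_\gamma J .
\end{equation}

We now estimate this codimension from below. Let $f\colon W\to Z$ be a
resolution, isomorphic over $\{\Delta\ne0\}$, on which $\{\Delta=0\}$ has
simple normal crossing support $D=\sum D_i$. A point of $\LL_0$ gives $k$ disks
in $Z$, which lift to disks $\beta_1,\dots,\beta_k$ in $W$. Near a general
point of $\LL_0$ these lifts vary holomorphically. So do the points $p$ at
which they meet $D$, and the contact orders $c_i$ with the $D_i$ at each such
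point are constant. A contact point at the center of a disk stays at the
center.

Let $v_p$ be the monomial valuation with weights $c_i$. It is integral, and
$v_p(S)$ and $v_p(J)$ are the orders of $S$ and $J$ on the disk at $p$. As a
section of $K_W+D$, the form $dx_1\wedge\dots\wedge dx_n$ has divisor
$f^*J+\sum A_Z(D_i)D_i$. Hence the image $\Lambda_p$ of
$\beta_j^*T_W(-\log D)$ in $\OO_p^{\,n}$ has colength
\[
m_p=v_p(J)+A_Z(v_p).
\]
On each disk, $\sum m_p$ is at most a constant times $\ord_\gamma\Delta$, the
constant depending only on $W$ and $x$. We choose $M$ larger than this at the
outset. The natural map
\[
V\longrightarrow\bigoplus_{j,p}\OO_p^{\,n}/\Lambda_p
\]
would then be onto, were it not for the requirement that the $k$ polynomials
$R_0+R_j$ have a common constant term. So its cokernel has dimension at most
$n(k-1)$.

Consider a tangent vector to $\LL_0$ at the general point, and denote
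derivatives along it by a dot. Since contact orders are constant,
$\dot\beta_j+\dot p\,\beta_j'$ is a section of $\beta_j^*T_W(-\log D)$ near
$p$. So the image of the tangent space in $\OO_p^{\,n}/\Lambda_p$ has dimension
at most one, and it is zero if $p$ is a center. It follows that
\[
\operatorname{codim}\LL_0\ge
\sum_{p\text{ a center}}m_p+\sum_{\text{other }p}(m_p-1)-n(k-1).
\]
On each disk $\sum_p v_p(J)=\ord_\gamma J$. Comparing with (\ref{eq:upper}), we
get
\begin{equation}\label{eq:count}
\sum_{p\text{ a center}}A_Z(v_p)+\sum_{\text{other }p}(A_Z(v_p)-1)\le n(k-1).
\end{equation}

Near a point $p$ which is not a center, the disk is a limit of disks in the
smooth locus of $Z$, where $J$ and $S$ are Cartier. So $v_p(J)$ and $v_p(S)$
are integers. Then $A_Z(v_p)=m_p-v_p(J)$ is an integer, and it is positive
because $Z$ is klt. The second sum in (\ref{eq:count}) is thus nonnegative.
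Finally, on each disk $\sum_p v_p(S)=\ord_\gamma S$. So each of the $k$ centers
is a contact point, with $v_p(S)\equiv\ord_\gamma S\pmod\Z$. By
(\ref{eq:count}), one of them gives the required valuation.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:age}]
Let $S$ have index $r$ at $z$. Shrinking $Z$ and adding a principal divisor to
$S$, we may assume that $Z$ is affine, $S$ is effective, and $rS=\dv\varphi$.
Let $\widetilde Z\to Z$ be the index one cover given by $\theta^r=\varphi$, and
let $g$ generate its Galois group. Then $\widetilde Z$ is klt, $g$ fixes the
point over $z$, and the cover is \'etale outside $N$.

Apply proposition \ref{prop:sym} to $\widetilde Z$, with the inverse images of
$N$ and of $N\cup S$. We get an arc $\widetilde\gamma$ and a root of unity
$\zeta$, of order $k$, say. The image of $\widetilde\gamma$ in $Z$ is
smoothable, and has the form $\gamma(w^k)$. If $\theta$ has order $a$ on
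$\widetilde\gamma$, then $\zeta^a$ is a primitive $r$th root of unity. So
$\ord_\gamma S=a/k$ has denominator exactly $r$. Choose $m\ge1$ with
$ma/k\equiv j/r\pmod\Z$, and apply proposition \ref{prop:count} to
$\gamma(w^m)$.
\end{proof}

\section{Orders of vanishing along the fiber.}

We return to the situation of the main theorem. We assume that $F$ is not a
point, that $X$ is affine with $K_X\sim0$, and we shrink $X$ around $P$ when
necessary. We write $A(v)=A_X(v)=A_Y(v)$. A quantity is \emph{bounded} if it is
bounded in terms of $n$ and $d$. The letter $C$ denotes a bounded positive
constant, not always the same one.

We may assume that the ample class on $F$ comes from a relatively ample line
bundle $L$ on $Y$. Indeed, $R^i\pi_*\OO_Y=0$ for $i>0$, so every class in
$H^2(F,\Z)$ comes from an analytic line bundle near $F$. By Grothendieck's
existence theorem and Artin approximation \cite{Ar2}, it comes from an
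algebraic one after an \'etale base change, which does not affect the theorem.

A bounded power of $L$ is globally generated, by effective base point freeness
\cite{Ko1}, in the relative form of \cite{Fu}. Since $H^i(Y,L^j)=0$ for $i>0$
and $j\ge0$, Castelnuovo--Mumford regularity shows that a further bounded power
is very ample. Increasing $d$, we assume from now on that $L$ is very ample.
Reduced projective schemes of bounded dimension and degree form a bounded
family, so $I_F\otimes L^e$ is globally generated for a bounded $e$.

Nadel vanishing and regularity give the following standard fact.

\smallskip
$(**)$ \emph{If $\fb$ is the multiplier ideal of an effective $\Q$-divisor
equivalent to $cL$ with $c<1$, or of a rational power of an ideal generated by
functions on $X$, then $\fb\otimes L^n$ is globally generated.}
\smallskip

For a nonzero section $\sigma$ of a line bundle on $Y$, let $\ord^-\sigma$ and
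$\ord^+\sigma$ be the least and the greatest of its multiplicities
$\ord_y\sigma$ at closed points $y\in F$. Since $Y$ is smooth, every integral
valuation $v$ with center in $F$ satisfies
\begin{equation}\label{eq:skoda}
\ord^-\sigma\le v(\sigma)\le A(v)\ord^+\sigma .
\end{equation}
The second inequality holds for real valuations as well.

\begin{lemma}\label{lem:izumi}
If $j\ge0$ and $0\ne\sigma\in H^0(Y,L^j)$, then
$\ord^+\sigma\le C(\ord^-\sigma+j)$. Consequently, the sections with
$\ord^-\sigma\ge b$ have codimension at most $C(b+j)^n$ in $H^0(Y,L^j)$.
\end{lemma}

\begin{proof}
Suppose first that $y$ and $y'$ lie on an irreducible curve in $F$ of degree at
most $d$. We may assume that $\ord_y\sigma+j>0$, since otherwise $\sigma$ is a
unit at $P$. Put $c=1/(2(\ord_y\sigma+j))$ and $\fb=\JJ(c\dv\sigma)$. This
ideal is trivial at $y$. By $(**)$, some section $\sigma'$ of $\fb\otimes L^n$
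is nonzero at $y$. Restricting it to the curve gives $\ord_{y'}\sigma'\le nd$.
But every element of $\fb$ has multiplicity greater than
$c\ord_{y'}\sigma-n$ at $y'$. Hence
\[
\ord_{y'}\sigma\le2n(d+1)(\ord_y\sigma+j).
\]

Each $F_i$ has a finite linear projection onto a projective space. The inverse
image of a line is connected \cite[Theorem 3.3.3]{Laz}, and its degree is at
most that of $F_i$. As $F$ is connected, any two of its points are joined by a
chain of at most $d$ curves of the kind just considered. This proves the
inequality. For the last statement, it suffices to impose multiplicity
$C(b+j)$ at a single point.
\end{proof}

\begin{lemma}\label{lem:hilb}
Let $\fj\subset\OO_Y$ be an ideal with zero set $F$, and let $a$ and $b$ be
positive integers. Suppose that $H^i(Y,\fj\otimes L^j)=0$ for $i>0$ and
$j\ge a$. Suppose also that for $a\le j\le a+n$, every section of $L^j$ with
$\ord^-\ge b$ is a section of $\fj\otimes L^j$. Then the scheme defined by
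$\fj$, embedded by $L^a$, belongs to a bounded family of projective schemes
which depends only on $n$, $d$, $a$ and $b$.
\end{lemma}

\begin{proof}
For $j\ge a$, the value of its Hilbert polynomial at $j$ is the codimension of
$H^0(\fj\otimes L^j)$ in $H^0(L^j)$. By lemma \ref{lem:izumi}, this leaves
finitely many possibilities at each of $n+1$ consecutive integers. So there are
finitely many possibilities for the Hilbert polynomial, and for the dimension
of the ambient projective space.
\end{proof}

\section{The index of an exceptional divisor.}

By an \emph{lc blowup} we mean a projective birational morphism
$\mu\colon X'\to X$, isomorphic away from $P$, such that $S=\mu^{-1}(P)$ is a
prime divisor, $-S$ is $\Q$-Cartier and ample, $X'$ is klt, and $(X',S)$ is log
canonical. Since $K_{X'}\sim(A(S)-1)S$ and $v(S)\le A_{X'}(v)$, we have
\begin{equation}\label{eq:compare}
v(S)\le A(v)\le A(S)\,A_{X'}(v).
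\end{equation}

\begin{lemma}\label{lem:gap}
For each integer $c\ge0$ there is an $\e_c>0$, depending only on $n$, $d$ and
$c$, with the following property. For any lc blowup, some closed interval of
length $\e_c$ in $\R/\Z$ contains none of the numbers $v(S)$, where $v$ is an
integral valuation centered at $P$ with $A(v)\le c$.
\end{lemma}

\begin{proof}
Choose $m_0$ such that $\fa=\mu_*\OO(-m_0S)$ generates the line bundle
$\OO(-m_0S)$, and put $\fb_k=\JJ(Y,\fa^{k/m_0})$. The definition of multiplier
ideals and the subadditivity theorem give
\begin{equation}\label{eq:approx}
k\,v(S)-A(v)<v(\fb_k)\le k\,v(S).
\end{equation}

Let $K(k,m)$ be the set of formal arcs in $Y$ which start on $F$ and along
which $\fb_k$ has order at least $m$. We claim that its number of irreducible
components is bounded in terms of $n$, $d$ and $m$. For $m=0$ this is clear.
For $m\ge1$, put $\fj=\JJ(I_F^{m+n})$. By Skoda's theorem,
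$I_F^{m+n}\subset\fj\subset I_F^m$. By \cite{ELS}, every section with
$\ord^-\ge n(m+n)$ lies in $I_F^{m+n}$. So Nadel vanishing allows us to apply
lemma \ref{lem:hilb} with $a=e(m+n)+1$. By $(**)$, the schemes defined by
$\fb_k+\fj$ and by $I_F$ are linear sections of the scheme defined by $\fj$.
They therefore vary in a bounded family, and so does the scheme of
$(m-1)$-jets of the first which start on the second. The components of this jet
scheme correspond to those of $K(k,m)$, which proves the claim.

By a \emph{cylinder} we shall mean an irreducible closed cylinder of formal
arcs starting on $F$. According to \cite[\S2]{ELM}, the generic order along a
cylinder $K$ is an integral valuation $v_K$ with
$A(v_K)\le\operatorname{codim}K$. Conversely, every integral valuation $v$
centered at $P$ comes from a cylinder of codimension $A(v)$. It is thus enough
to find intervals $I_c$, of length $\e_c$, which contain no $v_K(S)$ with
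$\operatorname{codim}K\le c$.

For $c=0$ there are no such cylinders. Suppose that $I_{c-1}$ has been found,
and put $k=\lceil3c/\e_{c-1}\rceil$. Let $K$ be a cylinder of codimension $c$
such that $v_K(S)$ lies in the middle third of $I_{c-1}$. Put $m=v_K(\fb_k)$.
By (\ref{eq:compare}) and (\ref{eq:approx}), we have $m\le kc$. If $K'$ is a
component of $K(k,m)$ which contains $K$, then
\[
v_K(S)\ge v_{K'}(S)\ge m/k>v_K(S)-c/k .
\]
Hence $v_{K'}(S)$ lies in $I_{c-1}$. This forces $\operatorname{codim}K'\ge c$,
so that $K'=K$. By the claim, the number of such cylinders $K$ is bounded in
terms of $n$, $d$ and $c$. We choose $I_c$ inside the middle third, between
their values.
\end{proof}

\begin{proposition}\label{prop:index}
If $A(S)$ is bounded for an lc blowup, then there is a bounded $m_0$ such that
$-m_0S$ is Cartier and globally generated.
\end{proposition}

\begin{proof}
Let $r$ be the index of $S$ at a point of $X'$. By theorem \ref{thm:age} and
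(\ref{eq:compare}), each $j/r$ with $0<j<r$ is congruent to some $v(S)$ with
$v$ integral and $A(v)\le nA(S)$. These valuations are centered at $P$, because
$v(S)\ne0$. By lemma \ref{lem:gap}, $r$ is bounded. So a bounded multiple of
$S$ is Cartier everywhere. Since $X'$ is klt and $-K_{X'}$ is nef, effective
base point freeness finishes the proof.
\end{proof}

\begin{lemma}\label{lem:exist}
There is an lc blowup with $A(S)$ bounded.
\end{lemma}

\begin{proof}
Birkar's theorem on complements \cite[Theorem 1.8]{Bi1}, applied to a Koll\'ar
component, gives a bounded integer $q$ and a function $h$ such that
$(X,\frac1q\dv h)$ is log canonical and has an lc place centered at $P$. Let
$\eta$ be the generic point of the center of this place on $Y$.

We use the following theorem of Kawakita \cite[Theorem 4.8]{Kk}. On a fixed
smooth germ, and for a fixed exponent $1/q$, a nonpositive minimal log
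discrepancy of an ideal is computed by a divisor whose log discrepancy on the
germ is bounded independently of the ideal. We apply it to
$(h)+\fm_\eta^{\,i}$ for large $i$, after completing $\OO_{Y,\eta}$ and passing
to the algebraic closure of its residue field. That field is isomorphic to
$\C$, so the bound depends only on $n$. We obtain an lc place $S$ of
$(X,\frac1q\dv h)$, centered at $P$, with $A(S)$ bounded.

Extract $S$ by \cite[Corollary 1.4.3]{BCHM}, and pass to the ample model $X'$
of $-S$. The crepant pullback of $\frac1q\dv h$ shows that $(X',S)$ is log
canonical, and that of a slightly smaller multiple shows that $X'$ is klt.
\end{proof}

\begin{proposition}\label{prop:vol}
Statements (2) and (3) of the main theorem hold.
\end{proposition}

\begin{proof}
Take $S$ as in lemma \ref{lem:exist}, and $m_0$ as in proposition
\ref{prop:index}. The $\fm_P$-primary ideal $\fa=\mu_*\OO(-m_0S)$ has
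multiplicity $m_0^n\vol(\ord_S)$. By (\ref{eq:skoda}) and lemma
\ref{lem:izumi}, $\vol(\ord_S)\le C$. This bounds the multiplicity of $\fa$,
and hence that of $X$. As $X$ is Cohen--Macaulay, Abhyankar's inequality bounds
the embedding dimension.

The multiplicity of $\fa$ is a positive integer, so $\vol(\ord_S)\ge m_0^{-n}$.
For a real valuation $v$ centered at $P$ and a function $h$, we have
\[
v(h)\le A(v)\ord^+h\le CA(v)\ord^-h\le CA(v)\ord_Sh .
\]
Therefore $A(v)^n\vol(v)\ge C^{-n}\vol(\ord_S)\ge(Cm_0)^{-n}$.
\end{proof}

\section{Sections of the anti-ample bundle.}

So far we have bounded the singularity. In order to bound the morphism $\pi$,
we need one more estimate.

\begin{proposition}\label{prop:tau}
There is a nonzero section $\tau$ of $L^{-1}$ with $\ord^+\tau\le C$.
\end{proposition}

By \cite[Theorem 1.3]{XZ2}, a klt singularity whose local volume is bounded
below has a Koll\'ar component of bounded log discrepancy. By proposition
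\ref{prop:vol}, we may therefore take $S\subset X'$ to be a Koll\'ar component
with $A(S)$ bounded. We take $m_0$ as in proposition \ref{prop:index}, and put
$\fa=\mu_*\OO(-m_0S)$.

Let $S_0$ denote $S$ as a variety, let $B_0$ be the different, and put
$M=-S|_{S_0}$. The pair $(S_0,B_0)$ is klt, the divisor
$-(K_{S_0}+B_0)\sim_\Q A(S)M$ is ample, and $m_0(K_{S_0}+B_0)$ is Cartier. Such
pairs form a bounded family \cite[Corollary 1.8]{HMX}. By \cite{Bi2}, there is
an $\alpha\in(0,1)$, bounded away from zero, such that $(S_0,B_0+\alpha G)$ is
klt for every effective $G\sim_\Q A(S)M$.

Let $W\to Y$ extract $S$, and for rational $t>0$ let $W_t$ be the ample model
of $tL-S$ over $X$. We keep the names $L$ and $S$ for the transforms of a
general member of $|L|$ and of $S$. Since $W$ is of Fano type over $X$, there
are finitely many values of $t$, which we call \emph{walls}, between which
$W_t$ does not change \cite{BCHM}. If $t$ is not a wall, then $L$ and $S$ are
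$\Q$-Cartier on $W_t$, and $K_{W_t}+S\sim A(S)S$. Every $W_t$ agrees with $Y$
over $X\setminus\{P\}$. Our task is to keep the walls away from zero.

\begin{lemma}\label{lem:fiber}
There is a $t_1\in(0,1)$, not a wall and bounded away from zero, such that for
each $t\le t_1$ which is not a wall, the fiber of $W_t$ over $P$ is $S$. In
particular, $S$ is not contracted.
\end{lemma}

\begin{proof}
Suppose that an integral valuation $v$, centered at $P$, has a center on $W_t$
which is not contained in $S$. (If $S$ is contracted, its transform is zero and
any $v$ will do.) For divisible $m$, a general $\sigma\in H^0(Y,L^{tm})$ with
$\ord_S\sigma\ge m$ defines a divisor on $W_t$ which does not contain that
center. Let $\sigma_0$ be a general section of $L$. On $W_t$, the divisor of
$\sigma/\sigma_0^{tm}$ is then $-tmL$ near the generic point of the center. So
$v(\sigma/\sigma_0^{tm})\le0$, and hence $\ord^-\sigma=0$. Lemma
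\ref{lem:izumi} and (\ref{eq:skoda}) give $m\le\ord_S\sigma\le Ctm$, so that
$t\ge1/C$.
\end{proof}

From now on, $t$ denotes a rational number in $(0,t_1]$ which is not a wall.
Below the first wall, $W_t$ maps to $X'$, and $K_{W_t}+S$ is pulled back from
$X'$. At a wall, the models on the two sides map to the ample model at the
wall. The divisor $S$ is relatively anti-ample on the lower side and relatively
ample on the upper side. By the negativity lemma it is not contracted, so both
morphisms are small. Increasing $t$ through a wall is thus a flip for $K+S$.

We recall the consequences which are familiar from Shokurov's special
termination; they follow from \cite[Lemma 3.38]{KM} and adjunction. The pair
$(W_t,S)$ is plt. Let $(S_t,B_t)$ be the klt pair obtained by adjunction, and
let $a_t$ be its log discrepancy function. Then $a_t$ is nondecreasing in $t$,
and $a_t\ge a_0$. For a divisor $\Gamma$ over $S_0$, the number $a_t(\Gamma)$
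increases strictly at a wall if $\Gamma$ lies over the locus where the flip is
not an isomorphism. If $\Gamma$ is a divisor on $S_t$, then $a_t(\Gamma)$ is the
reciprocal of an integer and is at least $a_0(\Gamma)\ge1/m_0$, so
\begin{equation}\label{eq:std}
a_t(\Gamma)\in\{1,\tfrac12,\dots,\tfrac1{m_0}\}.
\end{equation}

Put $H_t=(tL-S)|_{S_t}$, an ample $\Q$-divisor. We compare it with $M$ on a
common resolution of $S_0$ and $S_t$.

\begin{lemma}\label{lem:St}
\quad
\begin{enumerate}
\item $H_t\cdot M^{n-2}\le C$.
\item There are a klt pair $(S_t,\Theta)$ with $K_{S_t}+\Theta\sim_\Q0$ and an
effective $H\sim_\Q H_t$ such that $\Theta\ge\e H$, where $\e>0$ depends only on
$n$ and $d$.
\item A bounded multiple of $K_{S_t}+B_t$ is Cartier.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Filter $H^0(Y,L^{tm})$ by $\ord_S$. For large divisible $m$, Serre vanishing
identifies the $m$th graded piece with $H^0(S_t,mH_t)$. Multiplication by a
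general element of $\fa$ embeds each graded piece in the one $m_0$ steps
higher. So lemma \ref{lem:izumi}, with $b=2m$, gives
$(m/m_0)\,h^0(S_t,mH_t)\le Cm^n$. Hence $H_t^{n-1}\le C$. The difference
$H_t-M$ is $\Q$-linearly equivalent to an effective divisor, because $L|_{S_t}$
is effective and $a_t\ge a_0$. As $H_t$ and $M$ are nef, it follows that
$H_t\cdot M^{n-2}\le H_t^{n-1}$.

(2) We have $M^{n-1}\ge m_0^{1-n}$. By (1) and Siu's inequality
\cite[Theorem 2.2.15]{Laz}, $A(S)M-H_t/C$ is big. So there are effective
divisors $G\sim_\Q A(S)M$ on $S_0$ and $H\sim_\Q H_t$ on $S_t$ such that
$G\ge H/C$ on the common resolution. For a general effective
$G'\sim_\Q A(S)M$, the pair $(S_0,B_0+\alpha G+(1-\alpha)G')$ is klt, with
trivial log canonical class. Let $(S_t,\Theta)$ be crepant to it. Every divisor
on $S_t$ has $a_0\le1$, so $\Theta\ge\alpha H/C$.

(3) We follow an argument of Han, Qi and Zhuang \cite{HQZ}. Let $v$ be a
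valuation centered at a closed point of $S_t$. For divisible $m$, a nonzero
section of $-m(K_{S_0}+B_0)$ is also a section of $-m(K_{S_t}+B_t)$. As such,
its order along $v$ is at most
\[
m\bigl(a_0(v)/\alpha+a_t(v)-a_0(v)\bigr)\le m\,a_t(v)/\alpha .
\]
Counting dimensions gives
$a_t(v)^{n-1}\vol(v)\ge(\alpha A(S))^{n-1}M^{n-1}$. So the local volumes of
$(S_t,B_t)$ are bounded below. By \cite[Corollary 1.4]{XZ1}, such a lower bound
gives a bound for the index of every $\Q$-Cartier Weil divisor. The
denominators of $B_t$ are bounded by (\ref{eq:std}).
\end{proof}

\begin{lemma}\label{lem:walls}
The walls are bounded away from zero.
\end{lemma}

\begin{proof}
Call a wall below $t_1$ \emph{divisorial} if some prime divisor $\Gamma$ of
$S_t$, on one of its two sides, lies over the locus where the flip is not an
isomorphism. We first bound the number of these.

Since $(S_0,B_0)$ is bounded and klt, it has a resolution $\widehat S$ of
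bounded Picard number which contains all divisors with $a_0\le1$. Each map
$\widehat S\dashrightarrow S_t$ is then a birational contraction, so it
contracts a bounded number of divisors. Suppose that $\Gamma$ makes a wall
divisorial. Either it is exceptional over $S_0$, or it is a component of $B_0$,
or else $a_0(\Gamma)=1$. In the last case $a_{t_1}(\Gamma)>1$, so it is
contracted on $S_{t_1}$. Thus the number of such $\Gamma$ is bounded. By
(\ref{eq:std}) and strict monotonicity, each of them accounts for at most $2m_0$
walls.

Now let $t''$ be any wall, and let $t>t''$ be such that no divisorial wall lies
strictly between $t''$ and $t$. It suffices to prove that $t\le Ct''$, since we
can then descend from $t_1$ to the lowest wall in a bounded number of steps.

Take $t'$ slightly larger than $t''$. The map $W_t\dashrightarrow W_{t'}$ is an
isomorphism at the generic points of all divisors on $S_t$ and on $S_{t'}$. So
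the divisors $\Theta$ and $H$ of lemma \ref{lem:St} carry over to $S_{t'}$. They
give a klt pair $(S_{t'},\Theta-\e H)$ whose anti-log canonical class is
$\e(tL-S)|_{S_{t'}}$. The morphism $W_{t'}\to W_{t''}$ contracts some curves,
all of which lie in $S_{t'}$. On each such curve $\Sigma$ we have
$t''L\cdot\Sigma=S\cdot\Sigma>0$. By Kawamata's bound for the length of
extremal curves \cite{Ka1}, one of them satisfies
\[
\e\,(t/t''-1)\,S\cdot\Sigma=\e\,(tL-S)\cdot\Sigma\le2(n-1).
\]
But $A(S)\,S\cdot\Sigma=(K_{S_{t'}}+B_{t'})\cdot\Sigma\ge1/C$, by lemma
\ref{lem:St}(3). Hence $t\le Ct''$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:tau}]
By lemma \ref{lem:walls}, we can choose $t\le t_1$ below all walls and bounded
away from zero. Then $-S|_{S_t}$ is the pullback of $M$, and lemma
\ref{lem:St}(1) gives
\[
L\cdot S\cdot(-S)^{n-2}\le t^{-1}H_t\cdot M^{n-2}\le C
\qquad\text{on }W_t.
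\]

Choose $n$ general elements of $\fa$. They define a finite map of analytic
germs $\nu\colon(X,P)\to(\C^n,0)$. It lifts to a finite map from $X'$ to the
blowup of the origin, under which the exceptional divisor pulls back to $m_0S$.
Let $\sigma_0$ be a general section of $L$, and let $D\subset X$ be the image of
its divisor. By the projection formula, the hypersurface $\nu_*D$ has
multiplicity $m_0^{n-1}L\cdot S\cdot(-S)^{n-2}$ at the origin. Its equation
pulls back to an element $h$ of the ideal of $D$ such that $\ord_Sh$ is $m_0$
times this multiplicity.

Approximating $h$ within the ideal of $D$, we may take it to be algebraic. Then
$\tau=h/\sigma_0$ is a section of $L^{-1}$, and
$\ord^+\tau\le\ord^+h\le C\ord_Sh$ is bounded.
\end{proof}

\section{Proof of the main theorem.}

\begin{proof}[Proof of the Main Theorem]
Statements (2) and (3) were proved in proposition \ref{prop:vol}. By
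\cite[Theorem 1.1]{XZ2}, K-semistable Fano cones of a given dimension whose
local volumes are bounded below form a bounded family. It remains to bound the
scheme-theoretic fiber.

Keep $S$, $m_0$ and $\fa$ as in section 7, and put $\fj=\JJ(Y,\fa^n)$. By
Skoda's theorem, $\fj\subset\fa\OO_Y\subset\fm_P\OO_Y$. By Nadel vanishing,
$H^i(Y,\fj\otimes L^j)=0$ for $i>0$ and $j\ge1$. We check the other hypothesis
of lemma \ref{lem:hilb}, with $a=1$. Let $\tau$ be given by proposition
\ref{prop:tau}, and put
\[
c=\ord^+\tau,\qquad b=nm_0\bigl((n+1)c+1\bigr).
\]
Let $\sigma$ be a section of $L^j$, with $1\le j\le n+1$ and
$\ord^-\sigma\ge b$. We must show that
\[
v(\sigma)>nm_0\,v(S)-A(v)
\]
for every divisorial valuation $v$. We may assume that $A(v)\le nm_0\,v(S)$,
and then $v$ is centered at $P$. The product $\sigma\tau^j$ is a function on
$X$ of order at least $b$ along $S$, so $v(\sigma\tau^j)\ge b\,v(S)$. By
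(\ref{eq:skoda}),
\[
v(\sigma)\ge b\,v(S)-jc\,A(v)\ge nm_0\,v(S),
\]
as required.

By lemma \ref{lem:hilb}, the schemes defined by the ideals $\fj$, embedded by
$L$, form a bounded family. Since $\fm_P\OO_Y\otimes L$ is globally generated,
the fibers $\pi^{-1}(P)$ are linear sections of these schemes, so they form a
bounded family as well. In a bounded family, both the lengths at generic points
and the order of nilpotence of the nilradical are bounded. This proves (1).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
The fiber $F$ is rationally chain connected \cite{HM}. If it is smooth of
Picard number one, it is therefore a Fano manifold. By \cite{KMM}, its
anticanonical degree is bounded in terms of its dimension, and the main theorem
applies.
\end{proof}

\end{document}
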